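# Regional proximality along arithmetic and polynomial progressions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathbf{AP}^{[d]}=\mathbf{RP}^{[d]}$ for every minimal system and every $d$. We also obtain polynomial versions, in which the order of regional proximality is the number of polynomials, whatever their degrees. To do so we prove the conjectured optimal complexity bound for polynomial progressions: for $d\ge2$, the Host–Kra factor $Z_{d-1}$ is characteristic for any $d$ nonconstant integer polynomials with nonconstant differences.

## 1. Introduction

A *system* $(X,T)$ is a homeomorphism $T$ of a compact metric space $(X,\rho)$. A pair $(x,y)$ belongs to $\mathbf{RP}^{[d]}$ if for every $\varepsilon>0$ there are $x',y'$ within $\varepsilon$ of $x,y$ and $\mathbf n\in\mathbb Z^d$ such that $\rho(T^{\mathbf n\cdot\omega}x',T^{\mathbf n\cdot\omega}y')<\varepsilon$ for all nonzero $\omega\in\{0,1\}^d$. For minimal $X$, let $\pi_d:X\to X_d=X/\mathbf{RP}^{[d]}$ be the maximal $d$-step pro-nilfactor.

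Call $p=(p_1,\dots,p_d)\in\mathbb Z[n]^d$ *admissible* if, with $p_0=0$, all differences $p_i-p_j$ $(i\ne j)$ are nonconstant. Let $S_p(x_1,\dots,x_m;\varepsilon)$ be the set of $n\in\mathbb Z$ for which there are points $x_j'$ with $\rho(x_j,x'_j)<\varepsilon$ and
$$\operatorname{diam}\{T^{p_i(n)}x_1',\dots,T^{p_i(n)}x_m'\}<\varepsilon\qquad(1\le i\le d).$$
Put
$$\mathbf{RP}_p=\{(x,y):S_p(x,y;\varepsilon)\neq\emptyset\text{ for all }\varepsilon>0\}.$$
For $p=(n,2n,\dots,dn)$ this is the relation $\mathbf{AP}^{[d]}$ of Glasner, Huang, Shao and Ye [GHSY]. Taking $\mathbf n=(n,\dots,n)$ shows that $\mathbf{AP}^{[d]}\subset\mathbf{RP}^{[d]}$.

### Previous results

The reverse inclusion was known in the following cases.

* [GHSY] proved it for strictly ergodic distal systems whose topological and measurable pro-nilfactors agree.
* Glasner, Huang, Shao, Weiss and Ye [GHSWY, Theorem F] proved it for minimal systems that are open extensions of their maximal distal factor.
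* Álvarez [A] proved it for pairs that are minimal points of $X\times X$, also for actions of finitely generated abelian groups. He deduced that $\mathbf{AP}^{[d]}$ generates $\mathbf{RP}^{[d]}$ as a closed invariant equivalence relation.

### New results

A set $S\subset \mathbb Z$ is *thickly syndetic* if $\{n:[n,n+\ell]\subset S\}$ is syndetic for every $\ell$.

**Theorem A.** *For every minimal system and every $d\ge1$,*
$$\mathbf{AP}^{[d]}=\mathbf{RP}^{[d]}.$$
*More generally, let $p=(p_1,\dots,p_d)$ be admissible and suppose $\pi_d(x_1)=\dots=\pi_d(x_m)=z$. Then $S_p(x_1,\dots,x_m;\varepsilon)$ is thickly syndetic for every $\varepsilon>0$ in each of the following cases:*

1. *all the $p_i$ have degree one;*
2. *$\pi_d$ is open;*
3. *$z$ belongs to a certain residual set $\Omega\subset X_d$, independent of $p$ and $m$;*
4. *$(x_1,\dots,x_m)$ is a minimal point of $X^m$.*

By the known properties of $\mathbf{RP}^{[d]}$ [SY], it follows that in minimal systems $\mathbf{AP}^{[d]}$ is an equivalence relation, contains all proximal pairs, and is mapped onto $\mathbf{AP}^{[d]}$ by factor maps. This answers all three questions of [GHSY].

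Factor maps between minimal distal systems are open. So cases 2 and 4 extend the inclusions of [GHSWY] and, for $\mathbb Z$-actions, of [A] to all admissible families. I do not know whether the hypotheses in cases 2–4 can be dropped for nonlinear $p$.

Theorem A is deduced from a theorem on return times. For a factor map $\pi$ and an open set $U$, write $U^\pi=\operatorname{int}\pi(U)$. Put
$$R_p(U_0,\dots,U_d)=\Big\{n:\bigcap_{i=0}^dT^{-p_i(n)}U_i\ne\emptyset\Big\}.$$

**Theorem B.** *Let $X$ be minimal, let $p=(p_1,\dots,p_d)$ be admissible, and let $U_0,\dots,U_d$ be nonempty open sets.*

*(a) The set $R_p(U_0^{\pi_d},\dots,U_d^{\pi_d})\setminus R_p(U_0,\dots,U_d)$ is not piecewise syndetic.*

*(b) If $d\geq 2$ and $R_p(U_0^{\pi_{d-1}},\dots,U_d^{\pi_{d-1}})\neq\emptyset$, then $R_p(U_0,\dots,U_d)$ is syndetic.*

Part (a) was proved with the infinite-step pro-nilfactor in [GKLMRR], building on [GHSWY, Q]. Kousek [Ko] reduced the step to one more than the Host–Kra complexity of $p$, which already gives (a) for linear families. Ye and Yu [YY] obtained the lifting of recurrence in (b) with a step depending on $p$. The new point in Theorem B is the value of the step for arbitrary polynomials. It comes from the proof of the next theorem.

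Write $\mathbb E_n$ for the uniform mean $\lim_{N-M\to\infty}\frac1{N-M}\sum_{M\le n<N}$, and $Z_k$ for the Host–Kra factors.

**Theorem C.** *Let $(X,\mu,T)$ be an invertible ergodic system, let $p=(p_1,\dots,p_d)$ be admissible, and let $f_0,\dots,f_d\in L^\infty(\mu)$.*

*(a) If $E(f_j|Z_d)=0$ for some $j\geq 0$, then*
$$\mathbb E_n\Big|\int\prod_{i=0}^df_i\circ T^{p_i(n)}\,d\mu\Big|^2=0.$$

*(b) If $d\ge2$ and $E(f_j|Z_{d-1})=0$ for some $j\ge1$, then $\mathbb E_n\prod_{i=1}^df_i\circ T^{p_i(n)}=0$ in $L^2(\mu)$.*

Part (b) solves a problem going back to Bergelson, Leibman and Lesigne [BLL]; see [F2, Problem 9] and [Ku2, Problem 34]. It was known in special cases, including linear families [HK1, Z] and $d\le3$ [F1]; see [L4, Ku1] for others. To my knowledge it was open even for unipotent affine maps of tori.

Finally, we extend the other main result of [GHSY], Theorems 4.4 and 4.5 there, to polynomials.

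**Corollary D.** *Let $(X,T)$ be any system, $\mu$ an ergodic measure, and $p=(p_1,\dots,p_d)$ admissible. If $(x,y)\in\operatorname{supp}(\mu\times_{Z_d}\mu)$, then the complement of every $S_p(x,y;\varepsilon)$ has Banach density zero. In particular, if $\mathbf{RP}_p$ is the diagonal, then $(X,\mu,T)$ is isomorphic to a $d$-step pro-nilsystem.*

Section 3 deduces Theorem A from Theorem B. Section 4 proves a degree bound for polynomial identities, and Section 5 transfers it to nilsystems. Section 6 completes the proofs.

## 2. Quoted results

A set is thickly syndetic exactly when its complement is not piecewise syndetic. Thickly syndetic sets are closed under finite intersections, and each meets any syndetic set in a syndetic set.

Factor maps between minimal systems are semi-open: $U^\pi\ne\emptyset$ for every nonempty open $U$. Applying this to small open subsets of $U$ gives
$$\pi(U)\subset\overline{U^\pi}.\tag{1}$$

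We use four further results.

**(K1)** [HKM, SY, DDMSY] For minimal $X$, each $\mathbf{RP}^{[k]}$ is a closed invariant equivalence relation. Every factor map from $X$ to a $k$-step nilsystem factors through $\pi_k$. The system $X_\infty=X/\bigcap_k\mathbf{RP}^{[k]}$ is an inverse limit of minimal nilsystems.

**(K2)** [GKLMRR, Theorem A] Let $X$ be minimal and let $\sigma:X\to X_\infty$ be the factor map. For admissible $p$ and nonempty open $U_i$, the set $R_p(U_0^\sigma,\dots,U_d^\sigma)\setminus R_p(U_0,\dots,U_d)$ is not piecewise syndetic.

**(K3)** [HK1, HK2, L2, L3] In an ergodic system, $Z_k$ is an inverse limit of ergodic $k$-step nilsystems and contains every $k$-step nilfactor. The mean in Theorem C(b) exists in $L^2$ for all bounded $f_i$. There is $s=s(p)$ such that replacing each $f_i$ by $E(f_i|Z_s)$ changes $\int\prod_{i=0}^d f_i\circ T^{p_i(n)}d\mu$ by a sequence $b(n)$ with $\mathbb E_n|b(n)|^2=0$.

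**(K4)** [L1] (a) Let $b(n)$ be a nonnegative continuous function evaluated along a polynomial orbit in a nilmanifold. Then $\mathbb E_nb(n)$ exists, and it is positive if $b(0)>0$. Indeed, on each residue class to a suitable modulus, the orbit lies in a subnilmanifold and is well distributed there.

(b) Let $H$ be a connected, simply connected nilpotent Lie group with a lattice $\Sigma$, and let $h:\mathbb Z^l\to H$ be polynomial. Suppose that $\chi\circ h$ has an irrational nonconstant coefficient for every nonzero continuous homomorphism $\chi:H\to\mathbb R$ with $\chi(\Sigma)\subset\mathbb Q$. Then $h(\cdot)\Sigma$ is well distributed in $H/\Sigma$, that is, equidistributed along every Følner sequence.

We call the homomorphisms $\chi$ with $\chi(\Sigma)\subset\mathbb Q$ *rational characters*.

## 3. Theorem B(a) implies Theorem A

Write $\pi=\pi_d$, and let $U_j$ be the open $\varepsilon$-ball about $x_j$. Let $\mathcal W$ be a finite cover of $X$ by nonempty open sets of diameter less than $\varepsilon$. By (1), the open set
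$$O=\bigcup_{W\in\mathcal W}W^\pi$$
is dense in $X_d$. Define
$$E=\bigcup_{(W_1,\dots,W_d)\in\mathcal W^d}\ \bigcap_{j=1}^mR_p(U_j^\pi,W_1^\pi,\dots,W_d^\pi).$$

Only finitely many return-time sets occur here. By Theorem B(a), there is a thickly syndetic set $E'$ such that each $n\in E\cap E'$ lies in $\bigcap_jR_p(U_j,W_1,\dots,W_d)$ for some $W_1,\dots,W_d\in\mathcal W$. Hence $E\cap E'\subset S_p(x_1,\dots,x_m;\varepsilon)$. It therefore suffices to show that $E$ is thickly syndetic.

*Case 1.* The sets $U_j^\pi$ may be disjoint, but by (1) they all have $z$ in their closure. Suppose that $T^{p_i(n)}z\in O$ for $1\le i\le d$, and choose $W_i$ with $T^{p_i(n)}z\in W_i^\pi$. Then $\bigcap_{i=1}^dT^{-p_i(n)}W_i^\pi$ is an open neighbourhood of $z$, so it meets every $U_j^\pi$. Thus
$$E\supset\bigcap_{i=1}^d\{n:T^{p_i(n)}z\in O\}.$$

For every $\ell$, the open set $\bigcap_{k=0}^\ell T^{-k}O$ is nonempty, so $z$ visits it syndetically. Hence $\{k:T^kz\in O\}$ is thickly syndetic. So is its preimage under any integer polynomial of degree one. Therefore $E$ is thickly syndetic.

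Taking $p=(n,\dots,dn)$ and $m=2$ gives $\mathbf{RP}^{[d]}\subset\mathbf{AP}^{[d]}$, and hence equality.

*Cases 2 and 3.* Let $\Omega$ be the complement of the union of the boundaries of the sets $U^\pi$, where $U$ runs over a countable base of $X$. This set is residual. In both cases $z\in U_j^\pi$ for all $j$; in case 3 this follows from (1). For every $n$, the nonempty open set $\bigcap_jU_j^\pi$ meets the dense set $\bigcap_{i=1}^dT^{-p_i(n)}O$. Hence $E=\mathbb Z$.

*Case 4.* The tuples for which the conclusion holds for all $\varepsilon$ form a closed invariant subset of $X^m$. Every tuple in the orbit closure of $(x_1,\dots,x_m)$ lies in a single fibre of $\pi$, and this orbit closure projects onto $X_d$. It therefore contains a tuple covered by case 3. Since it is minimal, all its tuples satisfy the conclusion. ∎

**Remarks on sharpness.** The proof of case 1 works for any factor with the property in Theorem B(a). For $p=(n,\dots,dn)$, any two points in a fibre of such a factor therefore form a pair in $\mathbf{AP}^{[d]}\subset \mathbf{RP}^{[d]}$. So in every minimal system, $X_d$ is the smallest factor for which Theorem B(a) holds.

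For other families, $\mathbf{RP}_p$ can be strictly larger than $\mathbf{RP}^{[d]}$. Let $T(u,v)=(u+\alpha,v+u)$ on $\mathbb T^2$ with $\alpha$ irrational, so that $\mathbf{RP}^{[2]}$ is the diagonal. The points $(0,0)$ and $(\frac1{2n},\frac12)$ show that $((0,0),(0,\frac12))\in\mathbf{RP}_{(n,3n)}$.

## 4. A degree bound for polynomial identities

Throughout, $\deg0=-\infty$.

**Proposition 4.1.** *Let $q_1,\dots,q_k\in\mathbb R[y]$ be distinct nonzero polynomials with zero constant term. If polynomials $Q_0,\dots,Q_k$ satisfy*
$$Q_0(x)+\sum_{i=1}^kQ_i(x+q_i(y))=0,$$
*then $\deg Q_0<k$.*

We need a classical form of Hermite interpolation. Let $\mathcal P_N$ be the space of real polynomials in $t$ of degree at most $N$. For fixed $N$ and $0\le r\le N+1$, define the $r$-dimensional subspaces
$$V_b(r)=(t+b)^{N-r+1}\mathcal P_{r-1}\quad(b\in\mathbb R),\qquad V_\infty(r)=\mathcal P_{r-1}.$$

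**Lemma 4.2.** *If $b$ runs over a finite subset of $\mathbb R\cup\{\infty\}$ and $\sum_b r_b=N+1$, then $\mathcal P_N=\bigoplus_bV_b(r_b)$.*

*Proof.* Use the nondegenerate bilinear form on $\mathcal P_N$ with $\langle t^j,t^l\rangle=\binom Nj^{-1}$ if $j+l=N$, and $0$ otherwise. It satisfies $\langle(t+b)^N,Q\rangle=Q(b)$.

Differentiating in $b$ shows that $Q$ annihilates $V_b(r)$ exactly when it vanishes to order at least $r$ at $b$. It annihilates $V_\infty(r)$ exactly when $\deg Q\le N-r$. A nonzero polynomial annihilating all the spaces would thus have more zeros than its degree. So the spaces span $\mathcal P_N$, and their dimensions add up to $N+1$. ∎

For $\theta>0$, give the monomial $x^jy^k$ the *$\theta$-weight* $j\theta+k$. A monomial occurring in $f\in\mathbb R[x,y]$ is *$\theta$-leading* if its weight is maximal among the monomials of $f$.

Suppose that $\theta<\theta'$, that $x^jy^k$ is $\theta$-leading, and that $x^{j'}y^{k'}$ is $\theta'$-leading. Then $(j-j')\theta\ge k'-k\ge(j-j')\theta'$, and hence
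$$j\le j',\qquad k'\le k.\tag{2}$$

Let $S\subset\mathbb R[y]$ be a finite set of polynomials with zero constant term. An *$S$-sum* is a polynomial of the form $\sum_{q\in S}Q_q(x+q(y))$.

**Lemma 4.3.** *Let $f$ be a nonzero $S$-sum, let $r=|S|$, and let $x^jy^k$ be a $\theta$-leading monomial of $f$.*

*(a) If $\deg q<\theta$ for all $q\in S$, then $k<r\theta$.*

*(b) If $\deg q>\theta$ for all $q\in S$, then $j<r$.*

*Proof.* Both parts use the following construction, for an integer $m\ge1$ to be chosen.

For real $b$, let $S_b$ consist of the $q\in S$ with $\deg(q-by^m)<m$. Let $S_\infty$ consist of those with $\deg q>m$. Put $r_b=|S_b|$ and write $f=\sum_bf_b$, where $f_b$ is an $S_b$-sum.

Let $w$ be the largest $m$-weight of a monomial occurring in any $f_b$, and put $N=\lfloor w/m\rfloor$. For a polynomial $g$, let $[g]\in\mathcal P_N$ be its part of $m$-weight $w$, evaluated at $(x,y)=(t,1)$. At least one $[f_b]$ is nonzero.

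We claim that if $N\ge r$, $b$ is real, and (a) is known for sets of size $r_b$, then
$$[f_b]\in V_b(r_b).\tag{3}$$
Indeed, $g(x,y)=f_b(x-by^m,y)$ is an $(S_b-by^m)$-sum whose monomials have $m$-weight at most $w$. By (a) with $\theta=m$, each of its monomials $x^uy^v$ of weight $w$ has $v<r_bm$. Hence $u>w/m-r_b\ge N-r_b$. Since $[f_b](t)=[g](t+b)$, this proves (3).

*Part (a).* We induct on $r$. For $q\in S$, the substitution $x\mapsto x-q(y)$ leaves the $\theta$-leading part of $f$ unchanged. So we may assume $0\in S$. If $r=1$, then $f$ depends only on $x$ and $k=0$.

Let $r\ge2$, and take $m=\max_{q\in S}\deg q$, so that $1\le m<\theta$. Then $S_\infty$ is empty and at least two classes are nonempty. Thus every $r_b<r$.

If $N<r$, then $k\le w<rm<r\theta$, as required. If $N\ge r$, then (3) holds by induction. Apply Lemma 4.2 to the spaces $V_b(r_b)$ together with $V_\infty(N+1-r)=\mathcal P_{N-r}$. It gives $[f]\notin\mathcal P_{N-r}$.

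So $f$ has an $m$-leading monomial $x^uy^v$ of weight $w$ with $u\ge N-r+1$. For this monomial, $v=w-um<rm$. By (2), $k\le v<r\theta$.

*Part (b).* We induct on $r$, the case $r=0$ being vacuous. Take $m=\min_{q\in S}\deg q>\theta$. Then $S_0$ is empty and $r_\infty<r$.

If $N<r$, then $j\le N<r$. Suppose $N\ge r$. Part (a) gives (3) for all real $b$. The induction hypothesis with $\theta=m$ gives $[f_\infty]\in V_\infty(r_\infty)$. Apply Lemma 4.2 to these spaces together with $V_0(N+1-r)=t^r\mathcal P_{N-r}$. It gives $[f]\notin t^r\mathcal P_{N-r}$.

So $f$ has an $m$-leading monomial $x^uy^v$ with $u<r$. By (2), $j\le u<r$. ∎

*Proof of Proposition 4.1.* If $Q_0\neq0$, then $Q_0(x)$ is a nonzero $\{q_1,\dots,q_k\}$-sum. Apply Lemma 4.3(b) with $\theta=1/2$. ∎

## 5. Nilsystems

Let $Y=G/\Gamma$ be a minimal nilsystem with Haar measure $\mu$, where $T$ is translation by $\tau$. As usual [HK3], we may assume that $G$ is generated by $\tau$ and its identity component $L$, and that $L$ is simply connected. Let $\mathfrak l$ be the Lie algebra of $L$. Then $D=\log\operatorname{Ad}\tau$ is a nilpotent derivation of $\mathfrak l$.

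Let $\mathfrak l_k$ be the span of the iterated brackets
$$[D^{k_1-1}\eta_1,[D^{k_2-1}\eta_2,\dots,D^{k_r-1}\eta_r]\dots],\tag{4}$$
where $r\ge1$, $\eta_j\in\mathfrak l$, $k_j\ge1$ and $\sum_j k_j\ge k$. For $r=1$ the expression means $D^{k_1-1}\eta_1$. Put $L_k=\exp\mathfrak l_k$.

We have $\mathfrak l_1=\mathfrak l$ and $[\mathfrak l,\mathfrak l_k]+D\mathfrak l_k\subset\mathfrak l_{k+1}$. So $L_k$ is normal in $G$, and $G/L_{k+1}$ is $k$-step nilpotent for $k\geq 1$. We check in §5.1 that the $L_k$-orbits are compact. Thus $Y_k=L_{k+1}\backslash Y$ is a $k$-step nilsystem. The operator $E(\cdot|Y_k)$ averages over $L_{k+1}$-orbits. It preserves continuity and commutes with $T$.

For $f_0,\dots,f_d\in L^\infty(Y)$, put
$$c(n)=\int\prod_{i=0}^df_i\circ T^{p_i(n)}\,d\mu,\qquad c_k(n)=\int\prod_{i=0}^dE(f_i|Y_k)\circ T^{p_i(n)}\,d\mu .$$

**Proposition 5.1.** *For admissible $p$, we have $\mathbb E_n|c(n)-c_d(n)|^2=0$. If $d\ge2$, then also $\mathbb E_n(c(n)-c_{d-1}(n))=0$.*

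The proof uses factorization of polynomial orbits, as in [L1, GT], and Leibman's idea of passing to a normal closure [L3]. Suspensions and logarithmic derivatives were used by Ouyang, Qiu and Ye [OQY] to prove connectedness of polynomial diagonal orbit closures.

We use standard Mal'cev theory [CG]. A lattice $\Sigma$ in a connected, simply connected nilpotent group defines the rational structure $\operatorname{span}_{\mathbb Q}\log\Sigma$ on the Lie algebra. Rational elements, rational connected subgroups and rational polynomial maps are defined through the logarithm. We need these facts:

* the terms of the lower central series are rational;
* a rational element has a positive power in $\Sigma$;
* conjugating $\Sigma$ by a rational element gives a commensurable lattice;
* if $\gamma$ is a rational polynomial map, then $n\mapsto\gamma(n)\Sigma$ is periodic.

For the last fact, note that the Mal'cev coordinates of $\gamma(n)^{-1}\gamma(n+q)$ are rational polynomials in $(n,q)$ that vanish at $q=0$.

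### 5.1. Reductions

The connected components of $Y$ are the $L$-orbits. If there are $q$ of them, then $T^q$ is minimal on each. Write a component as $Ly_0=L/\Lambda$, and let $T^qy_0=\alpha y_0$ with $\alpha\in L$. On this component,
$$T^q(u\Lambda)=\alpha A(u)\Lambda,$$
where $A$, conjugation by $\alpha^{-1}\tau^q$, is a unipotent automorphism of $L$ preserving $\Lambda$.

Form the connected, simply connected nilpotent group $\widehat G=L\rtimes\mathbb R$, in which $t$ acts by $A^t$. It has the lattice $\Lambda\rtimes\mathbb Z$. Let $\delta\in\widehat{\mathfrak g}$ be the logarithm of the generator of $\mathbb Z$, and put $\vartheta=\log(\alpha\exp\delta)$. Then $\delta$ is rational, $\vartheta-\delta\in\mathfrak l$, and $\operatorname{ad}\vartheta=qD$ on $\mathfrak l$.

Replacing $D$ by $qD$ does not change $\mathfrak l_k$. For $k\ge2$, the space $\mathfrak l_k$ is the $k$-th term of the lower central series of $\widehat{\mathfrak g}=\mathfrak l+\mathbb R\vartheta$. It is therefore rational, and the $L_k$-orbits are compact.

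By approximation in $L^{d+1}$, we may take the $f_i$ continuous. By telescoping, it suffices to prove the following for continuous functions and each index $j$:
$$E(f_j|Y_d)=0\ \Longrightarrow\ \mathbb E_n|c(n)|^2=0,\tag{5}$$
$$d\ge 2,\ \ E(f_j|Y_{d-1})=0\ \Longrightarrow\ \mathbb E_nc(n)=0.\tag{6}$$
Subtracting $p_j$ from all the polynomials leaves $c$ unchanged. After relabelling, we may take $j=0$.

Now write $p_i(qn+r)=p_i(r)+q\tilde p_i(n)$. The family $\tilde p$ is admissible and vanishes at $0$. The number $c(qn+r)$ is an average, over the components, of correlations for $T^q$, the family $\tilde p$ and the functions $f_i\circ T^{p_i(r)}$.

We may therefore assume that $Y=L/\Lambda$ is connected, that $p_i(0)=0$, that $D=\operatorname{ad}\vartheta|_{\mathfrak l}$, and that
$$T^n(u\Lambda)=\exp(n\vartheta)\,u\exp(-n\delta)\Lambda .$$

### 5.2. Invariance of the limit measures

In the next lemma, all groups other than lattices are connected, simply connected and nilpotent.

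**Lemma 5.2.** *Let $M/\Lambda'$ and $K/\Sigma$ be nilmanifolds, and let $H\le K$ be rational. Let $\gamma:\mathbb R\to K$ be a rational polynomial map, and let $h:\mathbb R\times M\to H$ be polynomial with $h(0,1)=1$. Assume that:*

*(i) for $n\in\mathbb Z$, the point $h(n,u)\gamma(n)\Sigma$ depends only on $u\Lambda'$;*

*(ii) there is no nonzero rational character $\chi$ of $H$ for which $\chi(h(t,u))$ is independent of $u$ and belongs to $\mathbb Q[t]$.*

*Let $\nu_n$ be the image of Haar measure under $u\Lambda'\mapsto h(n,u)\gamma(n)\Sigma$. Then $\mathbb E_n\nu_n$ exists weakly and is $H$-invariant.*

*Proof.* Take a basis $v_1,\dots,v_l$ of the Lie algebra of $M$. For $\omega\in\mathbb R^l$ and $m\in\mathbb Z^l$, put $\psi(m)=\exp(\sum_j\omega_jm_jv_j)$.

Let $\chi$ be a nonzero rational character of $H$. If $\chi(h(t,u))$ is independent of $u$, then by (ii) it has an irrational nonconstant coefficient. Otherwise, some nonconstant coefficient of $\chi(h(n,\psi(m)))$ is a nonzero multiple of a nonconstant monomial in $\omega$.

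There are countably many $\chi$. So for almost every $\omega$, each polynomial $\chi(h(n,\psi(m)))$ has an irrational nonconstant coefficient. In the same way, (K4)(b) shows that $\psi(m)\Lambda'$ is well distributed in $M/\Lambda'$ for almost every $\omega$. Fix $\omega$ with both properties.

Let $q$ be a period of $\gamma(n)\Sigma$. Having an irrational nonconstant coefficient is preserved by the substitution $n\mapsto qn+r$. By (K4)(b), the sequence
$$(n,m)\mapsto h(qn+r,\psi(m))\gamma(r)\Sigma$$
is well distributed in the orbit $H\gamma(r)\Sigma/\Sigma\cong H/(H\cap\gamma(r)\Sigma\gamma(r)^{-1})$.

Since any Følner sequence is allowed, we can average first in $m$ and then in $n$. This shows that $\mathbb E_n\nu_{qn+r}$ is the Haar measure of that orbit. Averaging over $r$ finishes the proof. ∎

Take $K=L^{d+1}$ and $\Sigma=\Lambda^{d+1}$. Define
$$a(t)=\big(\exp(p_i(t)\vartheta)\big)_{i=0}^d,\qquad \Phi(t,u)=\big(\exp(p_i(t)\vartheta)\,u\exp(-p_i(t)\delta)\big)_{i=0}^d\in K.$$
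Let $\nu_n$ be the image of $\mu$ under $u\Lambda\mapsto\Phi(n,u)\Sigma$. Then $c(n)=\int f_0\otimes\dots\otimes f_d\,d\nu_n$.

Consider pairs $(H,\gamma)$ in which $H\le K$ is rational and connected, $\gamma:\mathbb R\to K$ is a rational polynomial map with $\gamma(0)=1$, and
$$h(t,u):=\Phi(t,u)\gamma(t)^{-1}\in H\quad\text{for all }t,u.$$
The pair $(K,1)$ qualifies. Fix a pair with $\dim H$ minimal.

Then condition (ii) holds. Otherwise $\chi(h(t,u))=\beta(t)\in\mathbb Q[t]$ for some rational character $\chi\neq0$. Choose a rational $v\in\mathfrak h=\operatorname{Lie}(H)$ with $\chi(\exp v)=1$. The pair $(\ker\chi,\ \exp(\beta(t)v)\gamma(t))$ contradicts minimality.

Let $N$ be the smallest rational connected normal subgroup of $H$ containing all the elements
$$h(t,u)h(t,u')^{-1}=a(t)\,(uu'^{-1},\dots,uu'^{-1})\,a(t)^{-1}.\tag{7}$$
Write $\mathfrak n$ for its Lie algebra.

**Lemma 5.3.** *The measure $\mathbb E_n\nu_n$ exists and is $H$-invariant. The measure $\mathbb E_n(\nu_n\times\nu_n)$ exists and is $N\times\{1\}$-invariant.*

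*Proof.* The first statement is Lemma 5.2. For the second, apply that lemma with $M=L^2$, the maps $(h(t,u),h(t,u'))$ and $(\gamma,\gamma)$, and the rational connected group
$$\widetilde H=\{(g,g')\in H^2:gg'^{-1}\in N\}.$$

To check (ii), let $\chi$ be a rational character of $\widetilde H$ with $\chi(h(t,u),h(t,u'))=\beta(t)\in\mathbb Q[t]$. Setting $u=u'$ and using (ii) for $H$ shows that $\chi$ vanishes on the diagonal. Hence $\beta=0$ and $\chi(g,g')=\chi(gg'^{-1},1)$.

The subgroup $\{g\in N:\chi(g,1)=0\}$ is rational, connected and normal in $H$, and it contains the elements (7). It therefore equals $N$, and $\chi=0$. ∎

### 5.3. The groups $H$ and $N$ are large

**Lemma 5.4.** *For all $t\in\mathbb R$ and $\eta\in\mathfrak l$,*
$$\big(e^{p_i(t)D}\eta\big)_i\in\mathfrak n,\qquad \big(p_i'(t)\,e^{p_i(t)D}\eta\big)_i\in\mathfrak h .$$

*Proof.* The first assertion follows by taking logarithms in (7).

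By continuity, it suffices to prove the second for rational $t$ at which some $p_i'(t)\ne0$. Put $b(t)=\gamma(t)(\exp(p_i(t)\delta))_i$. This is a rational polynomial map into $\widehat G^{d+1}$, and $a(t)=h(t,1)b(t)$. Hence
$$\mathfrak h_t:=\operatorname{Ad}(a(t))^{-1}\mathfrak h=\operatorname{Ad}(b(t))^{-1}\mathfrak h$$
is a rational subalgebra of $\mathfrak l^{d+1}$. Consider the rational linear map
$$\lambda:\widehat{\mathfrak g}\to\widehat{\mathfrak g}^{\,d+1}/\mathfrak h_t,\qquad \lambda(v)=(p_i'(t)v)_i+\mathfrak h_t.$$
Its kernel $J$ is a rational subspace of $\mathfrak l$. The second assertion is equivalent to $J=\mathfrak l$.

By the first assertion, $\mathfrak h_t$ contains $(e^{(p_i(s)-p_i(t))D}\eta)_i$ for all $s\in\mathbb R$ and $\eta\in\mathfrak l$. Taking $s=t$ shows that it contains the diagonal copy of $\mathfrak l$, so $[\mathfrak l,J]\subset J$. Differentiating at $s=t$ gives $D\mathfrak l\subset J$. Thus $J$ is an ideal of $\widehat{\mathfrak g}$.

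Take left logarithmic derivatives in $a=h(\cdot,1)b$. This gives
$$(p_i'(t)\vartheta)_i\in\mathfrak h_t+b(t)^{-1}b'(t).$$
The vector $b(t)^{-1}b'(t)$ is rational, so $\lambda(\vartheta)$ is rational. A rational linear system with a real solution has a rational solution. Hence $\vartheta\in\vartheta_0+J$ for some rational $\vartheta_0\in\widehat{\mathfrak g}$.

Some positive power of $\exp\vartheta_0$ lies in $\Lambda\rtimes\mathbb Z$. So the base point of the factor nilmanifold $\exp(J)\backslash Y$ is periodic. This factor is connected and minimal, so it is a single point. Therefore $J=\mathfrak l$. ∎

We now bring in the degree bound.

**Lemma 5.5.** *Let $I\subset\{1,\dots,d\}$, $k=|I|$ and $\eta\in\mathfrak l$.*

*(a) There is $v\in\mathfrak n$ with $v_0=D^k\eta$ and $v_i=0$ for $i\in I$.*

*(b) If $k\ge1$, there is $v\in\mathfrak h$ with $v_0=D^{k-1}\eta$ and $v_i=0$ for $i\in I$.*

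*Proof.* Choose $s\ge d$ with $D^s=0$, and let $\mathcal A=\mathbb R[z]/(z^{s+1})$. Identify the dual of $\mathcal A$ with $\mathcal P_s$ by $\langle z^j,Q\rangle=Q^{(j)}(0)$. Then $\langle z^je^{bz},Q\rangle=Q^{(j)}(b)$.

Suppose a functional $(Q_i)_{i\in\{0\}\cup I}$ on $\mathcal A^{\{0\}\cup I}$ annihilates all the vectors $(z^je^{p_i(t)z})_i$, for $j\ge0$ and $t\in\mathbb R$. Taylor's formula gives $\sum_iQ_i(x+p_i(t))=0$. By Proposition 4.1, $\deg Q_0<k$. So the functional also annihilates $(z^k,0,\dots,0)$.

By duality, there are finitely many reals $t_l$ and polynomials $g_l(z)$ such that, modulo $z^{s+1}$,
$$\sum_lg_l(z)\equiv z^k,\qquad\sum_le^{p_i(t_l)z}g_l(z)\equiv0\quad(i\in I).\tag{8}$$

For (a), take $v_i=\sum_le^{p_i(t_l)D}g_l(D)\eta$ for $0\le i\le d$. This vector lies in $\mathfrak n$ by Lemma 5.4.

For (b), let $\varphi_b(z)$ be the power series $(e^{bz}-1)/z$. Integrating the second assertion of Lemma 5.4 from $0$ to $t$ shows that $(\varphi_{p_i(t)}(D)\xi)_i\in\mathfrak h$ for every $\xi\in\mathfrak l$. The first assertion at $t=0$ shows that $\mathfrak h$ contains the diagonal. So
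$$v_i=D^{k-1}\eta+\sum_l\varphi_{p_i(t_l)}(D)g_l(D)\eta$$
defines an element of $\mathfrak h$, and $v_0=D^{k-1}\eta$. For $i\in I$, (8) gives $\sum_l\varphi_{p_i(t_l)}g_l\equiv-z^{k-1}$ modulo $z^s$. Hence $v_i=0$. ∎

**Lemma 5.6.** *We have $L_d\times\{1\}^d\subset H$ and $L_{d+1}\times\{1\}^d\subset N$.*

*Proof.* Let $\xi$ be a bracket (4) with $\sum_j k_j\ge d$. Cover $\{1,\dots,d\}$ by subsets $I_1,\dots,I_r$, not necessarily disjoint, with $1\le|I_j|\le k_j$.

Apply Lemma 5.5(b) to $I_j$ and $D^{k_j-|I_j|}\eta_j$. It gives $v^{(j)}\in\mathfrak h$ that vanishes on $I_j$ and has zeroth coordinate $D^{k_j-1}\eta_j$. Brackets are computed coordinatewise, so the iterated bracket of $v^{(1)},\dots,v^{(r)}$ is $(\xi,0,\dots,0)$. This vector lies in $\mathfrak h$.

If $\sum_j k_j\ge d+1$, choose the cover with $0\le|I_1|\le k_1-1$ instead. Take $v^{(1)}\in\mathfrak n$ from Lemma 5.5(a), applied to $I_1$ and $D^{k_1-1-|I_1|}\eta_1$. Since $\mathfrak n$ is an ideal of $\mathfrak h$, we get $(\xi,0,\dots,0)\in\mathfrak n$. ∎

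*Proof of Proposition 5.1.* Suppose a probability measure on a power of $Y$ is invariant under $L_{k+1}$ acting on one coordinate alone. Condition on the other coordinates and on the $L_{k+1}$-orbit of that coordinate. The conditional measures are then the Haar measures of the orbits. So a tensor product of continuous functions has integral zero whenever the function $f$ in that coordinate satisfies $E(f|Y_k)=0$.

By Lemmas 5.3 and 5.6, this applies to $\mathbb E_n(\nu_n\times\nu_n)$ with $k=d$, which gives (5). It applies to $\mathbb E_n\nu_n$ with $k=d-1$, which gives (6). ∎

## 6. The remaining proofs

### Proof of Theorem C

Let $c(n)=\int\prod_{i=0}^df_i\circ T^{p_i(n)}d\mu$. By (K3), when computing $\mathbb E_nc(n)$ or $\mathbb E_n|c(n)|^2$ we may replace each $f_i$ by $E(f_i|Z_s)$.

By martingale convergence, we may further replace it by $E(f_i|Y)$ for a suitable nilsystem factor $Y$ of $Z_s$, with an arbitrarily small error that is uniform in $n$. The nilsystem $Y$ is ergodic, hence minimal.

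The factor $Y_k$ is contained in $Z_k$. So $E(f_j|Z_k)=0$ implies $E(f_j|Y_k)=0$. Proposition 5.1 now gives (a).

Under the hypothesis of (b), it gives $\mathbb E_nc(n)=0$ for every bounded $f_0$. The $L^2$ mean in (b) exists by (K3). It is orthogonal to all bounded functions, so it is zero. ∎

### Proof of Theorem B

The passage from correlations to return times follows the strategy of [GKLMRR, Ko].

Take $k=d$ in (a) and $k=d-1$ in (b). Write $\pi=\pi_k=\kappa\circ\sigma$, where $\sigma:X\to X_\infty$ and $\kappa:X_\infty\to X_k$. Put
$$A=R_p(U_0^\pi,\dots,U_d^\pi),\qquad B=R_p(U_0,\dots,U_d).$$
Semi-openness gives $B\subset A$.

**Claim.** *Let $F\subset A$ be finite, and a singleton if $k=d-1$. Then $\{n:n+F\subset B\}$ is syndetic.*

First, the open set $(U_i^\sigma)^\kappa$ is dense in $U_i^\pi$. Indeed, if $W\subset U_i^\pi$ is nonempty and open, then $((U_i\cap\pi^{-1}W)^\sigma)^\kappa$ is a nonempty subset of $W\cap(U_i^\sigma)^\kappa$.

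It follows that $\bigcap_iT^{-p_i(a)}\kappa(U_i^\sigma)\neq\emptyset$ for each $a\in F$. Choose $u_{a,i}\in U_i^\sigma$ so that, for each $a$, the points $T^{-p_i(a)}u_{a,i}$ $(0\le i\le d)$ have the same image under $\kappa$.

By (K1), there are a nilsystem factor $\phi:X_\infty\to Y$ and continuous functions $f_i\ge0$ on $Y$ such that $f_i\circ\phi$ vanishes outside $U_i^\sigma$ and is positive at each $u_{a,i}$. Put $\bar f_i=E(f_i|Y_k)$, and define $c$ and $c_k$ as in Section 5.

Again by (K1), the map $X_\infty\to Y_k$ factors through $\kappa$. So for each $a$, the points $T^{-p_i(a)}\phi(u_{a,i})$ lie in the $L_{k+1}$-orbit of a single point $y_a$. Therefore $\bar f_i(T^{p_i(a)}y_a)>0$ for all $a$ and $i$. Now
$$\prod_{a\in F}c_k(n+a)=\int_{Y^F}\prod_{a\in F}\prod_{i=0}^d\bar f_i\big(T^{p_i(n+a)}w_a\big)\,d\mu^{F}(w).$$

At $n=0$, the integrand is positive on a neighbourhood of $(y_a)_{a\in F}$. By (K4)(a) and dominated convergence, the left side has positive uniform mean. By Proposition 5.1, $\prod_{a\in F}c(n+a)$ has the same mean. It is therefore positive on a syndetic set of $n$.

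For these $n$ we have $n+F\subset R_p(U_0^\sigma,\dots,U_d^\sigma)$. By (K2), the set of $n$ for which $n+F$ misses $R_p(U_0^\sigma,\dots,U_d^\sigma)\setminus B$ is thickly syndetic. Intersecting the two sets proves the claim.

Part (b) is immediate from the claim. For (a), we use the counting argument of [GKLMRR, Lemma 2.1]. Given $\ell$, choose an interval $I$ of length $\ell$ for which $|A\cap I|$ is maximal, and put $F=A\cap I$. Whenever $n+F\subset B$, maximality forces
$$A\cap(n+I)=n+F\subset B.$$
So $n+I$ misses $A\setminus B$ for a syndetic set of $n$. As $\ell$ is arbitrary, the complement of $A\setminus B$ is thickly syndetic. ∎

By Section 3, this also completes the proof of Theorem A.

### Proof of Corollary D

Let $U,V$ be the open $\varepsilon$-balls about $x,y$, and put $g=\min\{E(1_U|Z_d),E(1_V|Z_d)\}$. Since $(\mu\times_{Z_d}\mu)(U\times V)>0$, we have $\beta=\int g\,d\mu>0$.

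Partition $X$ into $l$ Borel sets of diameter less than $\varepsilon$. The conditional expectations of their indicators sum to $1$. So for each $n$ there are cells $W_1,\dots,W_d$ with
$$\int g\prod_{i=1}^dE(1_{W_i}|Z_d)\circ T^{p_i(n)}\,d\mu\ge\beta l^{-d}.$$

There are finitely many tuples of cells. By Theorem C(a) and telescoping, for all $n$ outside a set of Banach density zero, the corresponding set $\bigcap_{i=1}^dT^{-p_i(n)}W_i$ meets both $U$ and $V$ in positive measure. Every such $n$ belongs to $S_p(x,y;\varepsilon)$.

If $\mathbf{RP}_p$ is the diagonal, then $\mu\times_{Z_d}\mu$ is carried by the diagonal. Hence $X\to Z_d$ is a measurable isomorphism. ∎

## References

[A] A. Álvarez, *On higher order regionally proximal relations and topological characteristic factors for group actions*, arXiv:2605.02304.

[BLL] V. Bergelson, A. Leibman, E. Lesigne, *Complexities of finite families of polynomials, Weyl systems, and constructions in combinatorial number theory*, J. Anal. Math. 103 (2007).

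[CG] L. Corwin, F. Greenleaf, *Representations of Nilpotent Lie Groups and Their Applications, Part I*, Cambridge Univ. Press, 1990.

[DDMSY] P. Dong, S. Donoso, A. Maass, S. Shao, X. Ye, *Infinite-step nilsystems, independence and complexity*, Ergodic Theory Dynam. Systems 33 (2013).

[F1] N. Frantzikinakis, *Multiple ergodic averages for three polynomials and applications*, Trans. Amer. Math. Soc. 360 (2008).

[F2] N. Frantzikinakis, *Some open problems on multiple ergodic averages*, arXiv:1103.3808v3.

[GHSWY] E. Glasner, W. Huang, S. Shao, B. Weiss, X. Ye, *Topological characteristic factors and nilsystems*, J. Eur. Math. Soc. 27 (2025).

[GHSY] E. Glasner, W. Huang, S. Shao, X. Ye, *Regionally proximal relation of order $d$ along arithmetic progressions and nilsystems*, arXiv:1911.04691.

[GKLMRR] D. Glasscock, A. Koutsogiannis, A. N. Le, J. Moreira, F. K. Richter, D. Robertson, *A structure theorem for polynomial return-time sets in minimal systems*, arXiv:2511.02080.

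[GT] B. Green, T. Tao, *The quantitative behaviour of polynomial orbits on nilmanifolds*, Ann. of Math. 175 (2012).

[HK1] B. Host, B. Kra, *Nonconventional ergodic averages and nilmanifolds*, Ann. of Math. 161 (2005).

[HK2] B. Host, B. Kra, *Convergence of polynomial ergodic averages*, Israel J. Math. 149 (2005).

[HK3] B. Host, B. Kra, *Nilpotent Structures in Ergodic Theory*, Amer. Math. Soc., 2018.

[HKM] B. Host, B. Kra, A. Maass, *Nilsequences and a structure theorem for topological dynamical systems*, Adv. Math. 224 (2010).

[Ko] I. Kousek, *A refined structure theorem for polynomial return-time sets in minimal systems*, arXiv:2607.18987.

[Ku1] B. Kuca, *On several notions of complexity of polynomial progressions*, arXiv:2104.07339.

[Ku2] B. Kuca, *Joint ergodicity – 40 years on*, arXiv:2603.18974.

[L1] A. Leibman, *Pointwise convergence of ergodic averages for polynomial actions of $\mathbb Z^d$ by translations on a nilmanifold*, Ergodic Theory Dynam. Systems 25 (2005).

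[L2] A. Leibman, *Convergence of multiple ergodic averages along polynomials of several variables*, Israel J. Math. 146 (2005).

[L3] A. Leibman, *Multiple polynomial correlation sequences and nilsequences*, Ergodic Theory Dynam. Systems 30 (2010).

[L4] A. Leibman, *Orbit of the diagonal in the power of a nilmanifold*, Trans. Amer. Math. Soc. 362 (2010).

[OQY] K. Ouyang, J. Qiu, X. Ye, *Connectedness of polynomial diagonal orbit closures for minimal nilrotations and applications*, arXiv:2608.22508.

[Q] J. Qiu, *Polynomial orbits in totally minimal systems*, arXiv:2202.08782.

[SY] S. Shao, X. Ye, *Regionally proximal relation of order $d$ is an equivalence one for minimal systems and a combinatorial consequence*, Adv. Math. 231 (2012).

[YY] X. Ye, J. Yu, *A refined saturation theorem for polynomials and applications*, arXiv:2405.11251.

[Z] T. Ziegler, *Universal characteristic factors and Furstenberg averages*, J. Amer. Math. Soc. 20 (2007).
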